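# The Brunet–Derrida correction to second order for the Fleming–Viot process with drift −1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tough proved that the stationary $N$-particle Fleming–Viot system on the half-line with drift $-1$ selects the minimal quasi-stationary distribution, and that its jump rate per particle $\lambda_N$ tends to $1/2$. We prove that
$$\lambda_N=\frac12+\frac{\pi^2}{2(\log N+3\log\log N+O(1))^2}.$$
We also identify the first correction to the stationary empirical measure and the exact order of the remainder.

## 1. Introduction

Consider $N$ independent Brownian motions with drift $-1$ on $(0,\infty)$. When a particle hits $0$, it jumps to the position of one of the other $N-1$ particles, chosen uniformly.

We take the following facts from [12, §1 and Theorem 1.4]. The process is well defined, by a result of Villemonais: particles hit $0$ one at a time, and the jump times do not accumulate. It has a unique stationary law. For $N\ge12$ there is $\lambda_N\in(0,\infty)$ such that, from any initial law,
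$$\frac{\#\{\text{jumps in }[0,t]\}}{Nt}\longrightarrow\lambda_N\quad\text{almost surely}.$$
Let $(X^1,\dots,X^N)$ have the stationary law, and put $m=N^{-1}\sum_i\delta_{X^i}$. The minimal quasi-stationary distribution of one killed particle is $\pi_{\min}(dx)=xe^{-x}dx$.

### Previous results

Tough [12, Theorem 1.5] proved the selection principle: $m\to\pi_{\min}$ weakly in probability, and $\lambda_N\to1/2$. The proof is by compactness and gives no rate, apart from the bound $\lambda_N\ge\frac12-O(1/N)$ of [12, Lemma 2.1]. Berestycki and Tough [3] proved the analogous principle for the $N$-branching Brownian motion ($N$-BBM).

Brunet and Derrida [5] recently added a cut-off of order $1/N$ to the deterministic hydrodynamic equation of the Fleming–Viot system. They found that the flux then increases by an amount of order $(\log N)^{-2}$. For Brownian particles in a bounded domain, by contrast, the stationary bias is $O(1/N)$ [7].

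For noisy fronts, a correction of order $(\log N)^{-2}$ to the speed was predicted in [4]. It was proved for branching random walks with selection by Bérard and Gouéré [1], and for the stochastic FKPP equation by Mueller, Mytnik and Quastel [11], the latter with error $O(\log\log N/\log^3N)$.

Brunet, Derrida, Mueller and Munier [6] predicted that the next term is obtained by replacing $\log N$ with
$$L_N=\log N+3\log\log N .$$
This length appears rigorously in the work of Berestycki, Berestycki and Schweinsberg [2] on branching Brownian motion with absorption, and of Maillard [10] on the $N$-BBM. Those theorems concern times of order $\log^3N$ and suitably prepared initial conditions, rather than the stationary regime.

### New results

**Theorem 1.** There is $C<\infty$ such that, for all large $N$,
$$\Big|\lambda_N-\frac12-\frac{\pi^2}{2L_N^2}\Big|\le\frac{C}{\log^3N}.$$
Equivalently,
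$$\lambda_N=\frac12+\frac{\pi^2}{2\log^2N}-\frac{3\pi^2\log\log N}{\log^3N}+O\Big(\frac1{\log^3N}\Big).$$

For a signed measure $\mu$, let $\|\mu\|_{BL}$ be the supremum of $\mu(f)$ over $1$-Lipschitz $f$ with $|f|\le1$. Let $W_1$ be the Wasserstein distance for the cost $|x-y|$. We write $O_{\mathbb P}(\varepsilon_N)$ for $\varepsilon_N$ times a tight sequence.

**Theorem 2.** Let $\sigma(dx)=(x-x^3/6)e^{-x}dx$.

(a) There are $c,C\in(0,\infty)$ such that, for all large $N$,
$$c\,\frac{\log\log N}{\log^3N}\le\mathbb E\Big\|m-\pi_{\min}-\frac{\pi^2}{\log^2N}\,\sigma\Big\|_{BL}\le C\,\frac{\log\log N}{\log^3N}.$$

(b) $\displaystyle W_1(m,\pi_{\min})=\frac{2\pi^2}{\log^2N}+O_{\mathbb P}\Big(\frac{\log\log N}{\log^3N}\Big)$.

(c) $\max_iX^i=\log N+O_{\mathbb P}(\log\log N)$.

These theorems imply the selection principle, which we do not use. To my knowledge, even the order of $\lambda_N-\frac12$ had not been proved for the particle system. We do not identify the coefficient of $\log^{-3}N$.

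### Method

We apply one stationarity identity (§2) to several nonlinear functions of the configuration. First we show that $m$ almost dominates a sine profile of length $\log N-O(\log\log N)$ (§4). This gives the upper bound on $\lambda_N$ (§5), which in turn shows that $\sum_iX^ie^{X^i}$ is at most of order $N\log^3N=e^{L_N}$, in a logarithmic sense (§6). The lower bound uses a cut-off that depends on the configuration and is chosen by convex minimisation (§7).

The weights $e^x\sin(\pi x/\ell)$ and $xe^x$ are standard in this subject [2, 4, 10]. A barrier that responds to the population is used, in a different way, in [10].

**Conventions.** Throughout, $n=\log N$ and $N$ is sufficiently large. The constants $c,C>0$ are absolute and may change from line to line.

## 2. The balance identity

Let $\mathcal L=\frac12\partial_x^2-\partial_x$ and $\Omega=[0,\infty)^N\setminus\{0\}$. For $\mathbf x\in\Omega$ with empirical measure $m$, write
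$$S[f]=\sum_if(x_i)=Nm(f),\qquad I[f]=\frac{S[f^2]}{S[f]^2}.$$
We use throughout
$$g(x)=1-e^{-x},\qquad h(x)=xe^x,\qquad G=m(g),\qquad r=-\frac{m(\mathcal Lg)}{G}=\frac32\Big(\frac1G-1\Big).$$
Note that $\mathcal Lh=-h/2$ and $0<G\le1$.

Let $\mathbf X_t$ be the stationary process. By the ergodic theorem, its expected number of jumps per unit time is $N\lambda_N$. Define the law of the configuration just before a jump by
$$\hat{\mathbb E}F=\frac1{N\lambda_N}\,\mathbb E\sum_{\text{jump times }\tau\le1}F(\mathbf X_{\tau-}).$$
Under this law exactly one coordinate vanishes. For such $\mathbf x$, let $\mathbf x^j$ be obtained by replacing the zero coordinate with the nonzero coordinate $x_j$. Put
$$\mathcal AF=\sum_i\Big(\tfrac12\partial_i^2-\partial_i\Big)F,\qquad \mathcal JF(\mathbf x)=\sum_{j:\,x_j>0}\big(F(\mathbf x^j)-F(\mathbf x)\big),\qquad\Lambda=\frac{N\lambda_N}{N-1}.$$
It suffices to prove Theorem 1 for $\Lambda$.

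Call a function of one variable *regular* if it is $C^1$ and piecewise $C^2$. The next lemma is a nonlinear form of the identity behind [12, Proposition 2.4]. It is analogous to the basic adjoint relationship for reflected diffusions [8].

**Lemma 3.** Let $F$ be $C^2$ on $\Omega$, or a $C^2$ function of finitely many sums $S[f]$ with $f$ regular. Suppose that $\mathbb E|\nabla F|^2<\infty$, that $\mathbb E(\mathcal AF)_+<\infty$, and that the increments $F(\mathbf x^j)-F(\mathbf x)$ are bounded above. Then
$$\mathbb E\,\mathcal AF+\Lambda\,\hat{\mathbb E}\,\mathcal JF=0,\tag{2.1}$$
and both terms are finite.

*Proof.* By Itô's formula, $U=F(\mathbf X_1)-F(\mathbf X_0)$ is the sum of a centred stochastic integral, of $\int_0^1\mathcal AF(\mathbf X_t)dt$, and of the jumps of $F(\mathbf X_t)$. Hence $\mathbb EU_+<\infty$, and $\mathbb EU\in[-\infty,\infty)$ equals the left side of (2.1).

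If $F$ is truncated at $\pm K$, stationarity shows that the positive and negative parts of its increment have equal means. Letting $K\to\infty$, monotone convergence gives $\mathbb EU_+=\mathbb EU_-$. ∎

Suppose that $F_s$ satisfies these hypotheses for each $s\in(0,T]$, is $C^1$ in $s>0$, and is continuous at $s=0$. If $F_0$ is integrable and $\sup_s\mathbb E|\partial_sF_s|<\infty$, then (2.1) gives
$$\mathbb EF_0-\mathbb EF_T=\int_0^T\Big(\mathbb E(\mathcal A-\partial_s)F_s+\Lambda\hat{\mathbb E}\,\mathcal JF_s\Big)ds.\tag{2.2}$$

If $f$ is regular, $f(0)=0$ and $f>0$ elsewhere, then
$$\mathcal A\log S[f]=\frac{S[\mathcal Lf]}{S[f]}-\frac{S[f'^2]}{2S[f]^2},\qquad 1-\tfrac12I[f]\le\mathcal J\log S[f]\le1-\tfrac14I[f].\tag{2.3}$$
Indeed, $\mathcal J\log S[f]=\sum_j\log(1+p_j)$ with $p_j=f(x_j)/S[f]$, and $p-p^2/2\le\log(1+p)\le p-p^2/4$ on $[0,1]$.

**Lemma 4.**

(a) $\mathbb EG^{-6}\le C$, and $\mathbb E\,m([0,\delta])\le2\delta$ for every $\delta>0$.

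(b) $\frac12\mathbb EI[h]+\frac\Lambda4\hat{\mathbb E}I[h]\le\Lambda-\frac12$.

(c) $\frac12\le\Lambda\le C$ and $\hat{\mathbb E}G^{-2}\le C$.

(d) $\mathbb Er=\Lambda+O(1/N)$.

*Proof.* (a) We compare with reflected Brownian motions, as in [12, Appendix B]. Let $W^i$ be the driving Brownian motions. All jumps are upward, so
$$X^i_t\ge\sup_{0\le s\le t}\big(W^i_t-W^i_s-(t-s)\big).$$
The right sides are independent. As $t\to\infty$ they converge in law to exponential variables $\xi_i$ of rate $2$. Thus the stationary law stochastically dominates that of $(\xi_1,\dots,\xi_N)$, which gives the second claim. By the AM–GM and Jensen inequalities,
$$\mathbb EG^{-6}\le\big(\mathbb E\,g(\xi_1)^{-6/N}\big)^N\le\big(\mathbb E\,g(\xi_1)^{-1/2}\big)^{12}<\infty.$$

(b) Take $F=\log S[h]$. Since $g\le h\le h'\le1+2h$, we have $I[h]\le|\nabla F|^2\le8+2/(NG^2)$. Now apply (2.1) and (2.3).

(c) Part (b) gives $\Lambda\ge\frac12$. For $F=G^{-2}$ we have $|\nabla F|^2\le CG^{-6}$ and $|\mathcal AF|\le CG^{-4}$. With $p_j=g(x_j)/S[g]$,
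$$\mathcal JF=-G^{-2}\sum_j\big(1-(1+p_j)^{-2}\big)\le-\tfrac12G^{-2}.$$
So (2.1) gives $\Lambda\hat{\mathbb E}G^{-2}\le C$. Both upper bounds follow, since $G\le1$.

(d) Take $F=\log S[g]$, and use $S[g'^2]/S[g]^2\le1/(NG^2)$ and $I[g]\le1/(NG)$. ∎

## 3. One-particle facts

For $b\in[2,\infty]$, let $P^b_s$ be the semigroup of Brownian motion with drift $-1$, killed at $0$ and, if $b<\infty$, reflected at $b$. Girsanov's theorem and the reflection principle give
$$e^{s/2}P^\infty_s(x,dy)=\sqrt{\frac2{\pi s}}\;e^{x-y}\,e^{-(x^2+y^2)/(2s)}\sinh\Big(\frac{xy}s\Big)dy.\tag{3.1}$$
In particular, $P_s^\infty h=e^{-s/2}h$ and $(P^\infty_s\exp)(x)\le e^x\min(1,x/\sqrt s)$. We use the following standard facts.

**(P1)** Let $f$ be regular, with $f,f',f''$ bounded, $f(0)=0$, and $f'(b)=0$ if $b<\infty$. For $s>0$, the function $P^b_sf$ is smooth up to the boundary and satisfies the same boundary conditions. Moreover $\partial_sP^b_sf=\mathcal LP^b_sf=P^b_s\mathcal Lf$.

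**(P2)** If $f\ge0$ is nondecreasing, then so is $P_s^bf$, and $P^b_sf\le P_s^\infty f$. This follows by synchronous coupling.

**(P3)** If $f\ge0$, $u>0$ and $f/u$ is nondecreasing on $(0,b)$, then $P^b_sf/P^b_su$ is nondecreasing.

This is the Karlin–McGregor argument [9]. Set $f(0)=u(0)=0$, run independent copies $X,Y$ from $x<y$, and consider $f(Y_s)u(X_s)-f(X_s)u(Y_s)$. By symmetry it has mean zero on the event that the paths have met by time $s$. Off that event it is nonnegative.

**(P4)** If $\phi$ is nondecreasing, $\phi(0)=0$ and $\mathcal L\phi\le0$ on $[0,2]$, then $\phi\ge c\,\phi(2)g$. Indeed, on $[0,2]$, $\phi$ is a concave function of $e^{2x}$.

**(P5)** On any interval of length $1$, $\sup(|\phi'|+|\phi''|)\le C\sup(|\phi|+|\mathcal L\phi|)$. To see this, bound $\phi'$ at one point by the mean value theorem, and integrate $(e^{-2x}\phi')'=2e^{-2x}\mathcal L\phi$.

For $0<k\le1$ define
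$$\lambda(k)=\frac{1+k^2}2,\qquad b_k=\frac{\pi-\arctan k}k\in\Big[\frac\pi k-1,\frac\pi k\Big],\qquad\varphi_k(x)=e^x\,\frac{\sin kx}k\quad(0\le x\le b_k).$$
Extend $\varphi_k$ beyond $b_k$ by the constant $\varphi_k(b_k)=e^{b_k}/\sqrt{1+k^2}$. Since $\varphi_k'(b_k)=0$, this function is regular. It is nondecreasing, and $\mathcal L\varphi_k=-\lambda(k)\varphi_k\mathbf 1_{x<b_k}$. Also
$$g\le\varphi_k\le\varphi_{k'}\le h\quad(k'\le k),\qquad e^x\min(x,1)\le2\varphi_k(x)\quad(x\le b_k).\tag{3.2}$$

## 4. A one-sided comparison

Fix
$$\delta=n^{-10},\qquad k_0=\frac\pi{n-300\log n},\qquad b=b_{k_0},\qquad\lambda_0=\lambda(k_0).$$
Then $e^b\le Nn^{-300}$. Define the probability measure
$$\nu(dx)=c_N\,e^{-x}\,\frac{\sin k_0x}{k_0}\,\mathbf 1_{(0,b)}(x)\,dx,$$
whose normalising constant satisfies $1\le c_N\le2$.

In this section $P_s=P_s^b$. This semigroup is self-adjoint in $L^2((0,b),e^{-2x}dx)$. It has the orthogonal eigenbasis $e^x\sin\kappa_jx$, $j\ge1$, where $\kappa_jb+\arctan\kappa_j=j\pi$. The eigenvalues are $e^{-(1+\kappa_j^2)s/2}$, the squared norms are at least $b/2$, and $\kappa_1=k_0$. In particular $\nu P_s=e^{-\lambda_0s}\nu$. Integration by parts gives
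$$-\nu(\mathcal Lf)\le\lambda_0\,\nu(f)\qquad\text{if }f(0)=0\text{ and }f'(b)\ge0.\tag{4.1}$$

**Proposition 5.** Let $\chi\ge0$ be regular, nondecreasing, and constant on $[b,\infty)$. Suppose that $\chi+|\chi'|+|\chi''|\le\delta^{-2}e^x$ on $[0,b]$. Then
$$\mathbb E\big(\nu(\chi)-m(\chi)\big)_+\le\delta\,\big(1+2\nu(\chi)\big).$$

*Proof.* Put
$$u(x)=1-(1-x/\delta)_+^3,\qquad f=u\chi,\qquad\alpha=\frac{\nu(f)}{\nu(u)},\qquad\Gamma=n^{42},\qquad T=n^4.$$
Since $u$ and $\chi$ are both nondecreasing, $\alpha\ge\nu(\chi)$. Also $\alpha\le2\nu(\chi)\le Cn^{22}\le\Gamma$.

Let $f_s=e^{\lambda_0s}P_sf$ and $u_s=e^{\lambda_0s}P_su$, extended as constants beyond $b$. They are regular by (P1). We will apply (2.2) to $\Psi(R_s)$, where
$$R_s=\frac{S[f_s]}{S[u_s]},\qquad\Psi(R)=(\alpha-R)_+^3.$$

*Step 1: bounds on $f_s$ and $u_s$.* By (P2), (3.1) and (3.2), we have $P_s\exp\le\exp$ and $P_1\exp\le2\varphi_{k_0}$. Hence $e^{\lambda_0s}P_s\exp\le Cn\exp$ on $[0,b]$ for all $s$.

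The functions $f,u,|\mathcal Lf|,|\mathcal Lu|$ are at most $Cn^{40}e^x$. So (P1) and (P5) give, for $\phi\in\{f_s,u_s\}$,
$$\phi+|\phi'|+|\phi''|\le\Gamma e^{x\wedge b}.\tag{4.2}$$
It follows that
$$\phi'^2\le2\Gamma e^b\phi+e^2\Gamma^2.\tag{4.3}$$
For $x\le1$ this is immediate. For $x>1$, take $t=\phi'(x)/(\Gamma e^b)\in[-1,1]$ in the inequality $0\le\phi(x-t)\le\phi(x)-t\phi'(x)+\frac12\Gamma e^bt^2$.

Since $u\ge\mathbf 1_{[1,2]}$, the spectral expansion gives
$$\langle\mathbf 1_{[1,2]},u_s\rangle\ge\langle\mathbf 1_{[1,2]},e^{\lambda_0s}P_s\mathbf 1_{[1,2]}\rangle\ge\frac{\langle\mathbf 1_{[1,2]},\varphi_{k_0}\rangle^2}{\langle\varphi_{k_0},\varphi_{k_0}\rangle}\ge cn^{-3}.$$
The function $u_s$ is nondecreasing, so $u_s(2)\ge cn^{-3}$. Moreover $\mathcal Lu_s\le0$, because $\mathcal Lu\le0$. By (P4),
$$S[u_s]\ge NG/\Gamma.\tag{4.4}$$
These bounds and Lemma 4(a) give the integrability required in (2.2).

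The function $f-\alpha u$ is orthogonal to $\varphi_{k_0}$. Since $\kappa_j\ge j\pi/(b+1)$ and $\kappa_1\le\pi/b$, we have $(\kappa_j^2-\kappa_1^2)/2\ge j^2/n^2$ for $j\ge2$. Therefore
$$\|f_T-\alpha u_T\|_\infty\le C\Gamma^2e^b\sum_{j\ge2}e^{-j^2n^2}\le\frac1N.$$
With (4.4), this gives
$$\mathbb E\Psi(R_T)\le C\Gamma^3/N^3.\tag{4.5}$$

*Step 2: the sign of the contribution from beyond $b$.* Put $U(s)=P_su(b)$ and $\rho(s)=P_sf(b)/U(s)$. Then $U'\le0$, because $\mathcal Lu\le0$.

By (P3), $P_sf\le\rho(s)P_su$ on $[0,b]$. Applying $P_t$ to this inequality shows that $\rho$ is nonincreasing. Integrating it against $\nu$ shows that $\rho\ge\alpha$. So for any fixed $R\le\alpha$, the product $U(s)(\rho(s)-R)$ is nonincreasing in $s$. Thus $\phi=f_s-Ru_s$ satisfies
$$(\mathcal L-\partial_s)\phi=-\lambda_0\phi-e^{\lambda_0s}\,\partial_s\big[U(\rho-R)\big]\,\mathbf 1_{x>b}\ge-\lambda_0\phi.\tag{4.6}$$

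*Step 3: the diffusion term.* Fix $s$ and $\mathbf x$. Freeze $R=R_s(\mathbf x)$ and let $\phi=f_s-Ru_s$, so that $S[\phi]=0$. Differentiation gives
$$\partial_iR_s=\frac{\phi'(x_i)}{S[u_s]},\qquad(\mathcal A-\partial_s)R_s=\frac{S[(\mathcal L-\partial_s)\phi]}{S[u_s]}-\frac{S[u_s'\phi']}{S[u_s]^2}.$$
When $R\le\alpha$, the first term in the last expression is nonnegative by (4.6). On $[0,\infty)$ we have $-3\Gamma^2\le\Psi'\le0$ and $0\le\Psi''\le6\Gamma$, and both derivatives vanish beyond $\alpha$. Using (4.3), (4.4) and $\Gamma^2\le e^b$, we get
$$(\mathcal A-\partial_s)\Psi(R_s)\le C\Gamma\,\frac{S[f_s'^2]+\Gamma^2S[u_s'^2]}{S[u_s]^2}\,\mathbf 1_{R\le\alpha}\le\frac{C\Gamma^5e^b}{NG^2}.$$

*Step 4: the jump term.* Write $R^j=R_s(\mathbf x^j)$. Then
$$R^j-R=\frac{f_s(x_j)-Ru_s(x_j)}{S[u_s]+u_s(x_j)},\qquad R^j\ge R/2.$$
If $R\ge2\alpha$, then $\mathcal J\Psi(R_s)=0$. Otherwise $R\le2\Gamma$, and (4.2) gives
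$$\sum_j(R^j-R)\ge\frac{S[f_s]}{S[u_s]+\Gamma e^b}-R\ge-\frac{R\,\Gamma e^b}{S[u_s]},\qquad\sum_j(R^j-R)^2\le\frac{(R+R^2)\Gamma e^b}{S[u_s]}.$$
Taylor's formula and (4.4) now give $\mathcal J\Psi(R_s)\le C\Gamma^5e^b/(NG)$.

*Step 5: conclusion.* By (2.2), (4.5) and Lemma 4,
$$\mathbb E(\alpha-R_0)_+^3\le C\Gamma^3/N^3+CT\Gamma^5e^b/N\le Cn^{-86}\le\delta^3.$$
Finally $m(\chi)\ge m(u)R_0$ and $\alpha\ge\nu(\chi)$, so
$$\big(\nu(\chi)-m(\chi)\big)_+\le\nu(\chi)\,m([0,\delta])+(\alpha-R_0)_+.$$
Take expectations and use Lemma 4(a). ∎

Write $\Delta(z)=m((z,\infty))-\nu((z,\infty))$.

**Corollary 6.** There is an absolute constant $c_1>0$ such that:

(a) $\mathbb E\,\Delta(z)_-\le C\delta$ for all $z\ge0$;

(b) $\mathbb E(r-\lambda_0)_+\le Cn^{-5}$;

(c) $\mathbb P\big(m(\varphi_{k_0})<c_1n^3\big)\le C\delta$;

(d) $\mathbb P(\max_iX^i\le b-10)\le C\delta$.

*Proof.* Fix a smooth nondecreasing $\chi_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[10,\infty)$, with $|\chi_0'|,|\chi_0''|\le\frac12$.

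(a) The density of $\nu$ is bounded by $C$. This proves the claim if $z+10\delta>b$. Otherwise apply Proposition 5 to $\chi(x)=\chi_0((x-z)/\delta)$.

(b) By (4.1) with $f=g$, we have $\frac32(1/\nu(g)-1)\le\lambda_0$. Hence $(r-\lambda_0)_+\le C(\nu(g)-G)_+/G$. Since $G-\nu(g)=\int_0^\infty e^{-z}\Delta(z)dz$, part (a) gives
$$\mathbb E(\nu(g)-G)_+^2\le\mathbb E(\nu(g)-G)_+\le C\delta.$$
Now use the Cauchy–Schwarz inequality.

(c) Take $\chi=\varphi_{k_0}$. Then $\nu(\chi)\ge k_0^{-2}\int_0^b\sin^2(k_0x)dx\ge cn^3$. Apply Proposition 5 and Markov's inequality.

(d) Do the same with $\chi(x)=e^b\chi_0(x-b+10)$, for which $\nu(\chi)\ge c$ by (3.2). ∎

## 5. The upper bound in Theorem 1

**Proposition 7.** $\Lambda\le\frac12+\frac{\pi^2}{2L_N^2}+Cn^{-3}$.

*Proof.* Let $a_0>0$ be a constant, chosen at the end. Put $k=\pi/(L_N-a_0)$ and $d=b_k$. For large $N$ we have $k\le k_0$ and $n\le d\le L_N-a_0$. Until $a_0$ is chosen, no constant depends on it.

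*The weight.* Define the regular functions
$$v(x)=\begin{cases}e^{3(x-d)/2},&x\le d,\\2-e^{-3(x-d)/2},&x\ge d,\end{cases}\qquad y=v-v(0),\qquad w=e^{-d}\varphi_k+\frac y8.$$
On $[0,d]$ we have $\sin(kx)/k\le\min(x,1+d-x)$. Hence $e^{-d}(\varphi_k+\varphi_k')\le C\sqrt v$. Also $\varphi_k'\le3\varphi_k+e$, by (3.2). Finally, $y\ge cv$ on $[1,\infty)$ and $y\ge xv(0)$ on $[0,1]$. These facts give, with an absolute constant $C_1$,
$$\begin{gathered}e^{-d}g\le w\le2,\qquad w^2\le C_1y,\qquad y\le8w,\\ w'^2+|y'|+|\mathcal Ly|\le Cv,\qquad|w'|+|\mathcal Lw|\le C(w+e^{-d}).\end{gathered}\tag{5.1}$$

The term $y/8$ is included to obtain
$$\mathcal Lw+\lambda(k)w\ge\frac v{64}-v(0).\tag{5.2}$$
For $x<d$, this holds because $(\mathcal L+\lambda(k))v=(\lambda(k)-\frac38)v\ge v/8$. For $x>d$, we have $\lambda(k)e^{-d}\varphi_k\ge\frac12$ and $\mathcal Lv\ge-\frac{21}8$, so the left side is at least $\frac{11}{64}\ge v/64$.

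*The test function.* Put
$$Z=S[w],\qquad Y=S[y],\qquad Q=\frac Y{(1+Z)^2}\le2,\qquad\eta=Nv(0)\le N^{-1/2}.$$
Thus $S[v]=Y+\eta$. Fix a smooth $\Phi$ on $(0,\infty)$ such that $z\Phi'(z)$ is at least $1$ everywhere, equals $2+8C_1$ on $(0,22]$, and equals $1$ on $[30,\infty)$. Let
$$F=\Phi(Z)-2C_1Q.$$
Its jump increments are bounded.

*The jump term.* We claim that $\mathcal JF\ge1$. With $p_j=w(x_j)/(1+Z)$,
$$\mathcal JQ\le Q-Q\sum_j\big(1-(1+p_j)^{-2}\big).$$

If $Z\ge20$, the sum is at least $\sum_j(2p_j-3p_j^2)\ge\frac{20}{21}(2-\frac6{21})\ge\frac32$. So $\mathcal JQ\le-Q/2$. By (2.3) and (5.1), $\mathcal J\Phi(Z)\ge1-\frac12I[w]\ge1-C_1Q$. The claim follows in this case.

If $Z<20$, then $\mathcal J\Phi(Z)\ge\frac12(2+8C_1)$ and $\mathcal JQ\le2$. The claim follows again.

*The diffusion term.* We have
$$\mathcal AQ=\frac{S[\mathcal Ly]}{(1+Z)^2}-\frac{2YS[\mathcal Lw]+2S[y'w']}{(1+Z)^3}+\frac{3YS[w'^2]}{(1+Z)^4}.$$
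Since $Ne^{-d}\le\min(1,Z/G)$, (5.1) gives $S[|w'|+|\mathcal Lw|]\le C\min(1+Z,Z/G)$. Consequently
$$|\mathcal AQ|\le C\frac{Y+\eta}{(1+Z)^2},\qquad|\mathcal AF|+|\nabla F|^2\le CG^{-2}.$$
For $Z\ge30$, (2.3), (5.1) and (5.2) give, with an absolute constant $C_2$,
$$\mathcal AF\ge-\lambda(k)-\frac\eta Z+\frac{Y+\eta}{64Z}-C_2\frac{Y+\eta}{Z^2}.$$
Hence $\mathcal AF\ge-\lambda(k)-\eta$ whenever $Z\ge K:=\max(30,64C_2)$.

*Conclusion.* By Lemma 3,
$$\Lambda\le-\mathbb E\mathcal AF\le\lambda(k)+\eta+C\,\mathbb E\big[G^{-2}\mathbf 1_{Z<K}\big].$$
By (3.2), $Z\ge Ne^{-d}m(\varphi_{k_0})\ge e^{a_0}n^{-3}m(\varphi_{k_0})$. Choose $a_0$ with $c_1e^{a_0}\ge K$. Corollary 6(c) then gives $\mathbb P(Z<K)\le C\delta$. By Cauchy–Schwarz,
$$\Lambda\le\frac12+\frac{\pi^2}{2(L_N-a_0)^2}+Cn^{-5},$$
which proves the proposition. ∎

## 6. The exponential mass

Let $M=\sum_ih(x_i\wedge3n)$.

**Proposition 8.** $\mathbb E\log M\le L_N+C$.

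*Proof.* Let $q_s=e^{s/2}P^\infty_s\varphi_1$. The functions $\varphi_1$ and $h/\varphi_1$ are nondecreasing, and $-\varphi_1\le\mathcal L\varphi_1\le0$. By (P1)–(P3), $q_s$ has the same three properties.

First we show that
$$I[q_s]\le I[h].\tag{6.1}$$
Order the $x_i$ increasingly, and put $p_i=q_s(x_i)/S[q_s]$ and $\tilde p_i=h(x_i)/S[h]$. The sequence $\tilde p_i-p_i$ sums to zero and changes sign at most once, from negative to positive. The sequence $\tilde p_i+p_i$ is nondecreasing. Hence $\sum_i(\tilde p_i-p_i)(\tilde p_i+p_i)\ge0$, which is (6.1).

For $x\ge1$ we have $0\le q_s'\le q_sh'/h\le2q_s$. For $x\le1$, (P5) gives $|q_s'|\le Cq_s(2)$. By (P4), $S[q_s]\ge cq_s(2)NG$. Therefore
$$\frac{S[q_s'^2]}{S[q_s]^2}\le4I[h]+\frac C{NG^2}.$$

Apply (2.2) to $F_s=\log m(q_s)$ with $T=n^2$. Here $|\partial_sF_s|\le\frac12$ and $(\mathcal L-\partial_s)q_s=-q_s/2$. By (2.3), (6.1) and Lemma 4,
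$$\mathbb EF_0-\mathbb EF_T\ge T\Big(\Lambda-\frac12-2\,\mathbb EI[h]-\frac\Lambda2\hat{\mathbb E}I[h]-\frac CN\Big)\ge-T\Big(3\big(\Lambda-\tfrac12\big)+\frac CN\Big).$$
The right side is at least $-C$ by Proposition 7. Since $\varphi_1$ is bounded, $\mathbb E\log m(q_T)\le C$.

Restrict the kernel (3.1) to $y\in[1,2]$ and use $\sinh t\ge t$. This gives $q_T(x)\ge cn^{-3}h(x)$ for $x\le3n$. As $q_T$ is nondecreasing, $m(q_T)\ge cM/(Nn^3)=cMe^{-L_N}$. ∎

## 7. The lower bound in Theorem 1

**Proposition 9.** $\Lambda\ge\frac12+\frac{\pi^2}{2L_N^2}-Cn^{-3}$.

*Proof.* *Step 1: a family of weights.* Put
$$\beta=\lambda_0-\tfrac12=O(n^{-2}),\qquad\theta(x)=2\tanh(4x/n),\qquad\zeta(x)=\beta\int_0^x\theta(z)\,dz.$$
For $\ell\ge n/2$ and $0\le x\le\ell-3$, write $k=\pi/\ell$ and define
$$w_\ell(x)=e^{3+x-\ell+\zeta(x)}\,\frac{\sin kx}k,\qquad a_\ell(x)=\frac{1-kx\cot kx}\ell,$$
with $a_\ell(0)=0$. Since $t\cot t\le1$ on $(0,\pi)$,
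$$-\frac1{\ell-x}\le k\cot kx\le\frac1x.$$
It follows that $0\le a_\ell\le1/(\ell-x)\le\frac13$. It also follows that $w_\ell'=(1+\zeta'+k\cot kx)w_\ell$ satisfies $0\le w_\ell'\le3w_\ell+C$. Differentiating in $\ell$ gives
$$\partial_\ell w_\ell=-(1-a_\ell)w_\ell,\qquad\partial_\ell^2w_\ell=\big(1-2a_\ell-(kx/\ell)^2\big)w_\ell\ge\tfrac14w_\ell.\tag{7.1}$$

The factor $e^\zeta$ is included to obtain
$$\mathcal Lw_\ell\le\big(-\lambda(k)-\beta a_\ell+Cn^{-3}\big)w_\ell.\tag{7.2}$$
To prove this, compute
$$\frac{\mathcal Lw_\ell}{w_\ell}+\lambda(k)+\beta a_\ell=\frac{\zeta''+\zeta'^2}2+\frac\beta\ell+\beta\Big(\theta(x)-\frac x\ell\Big)k\cot kx.$$
The first two terms are $O(n^{-3})$. If $x\ge\ell/2$, then $\theta(x)\ge1$ and $\cot kx\le0$, so the last term is nonpositive. If $x<\ell/2$, it is at most $\beta\theta(x)/x\le8\beta/n$.

*Step 2: the cut-off.* For $\mathbf x\in\Omega$ let $\ell_0=\max(n/2,\,3+\max_ix_i)$, and define
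$$H(\ell,\mathbf x)=\ell+\frac{S[w_\ell]}G,\qquad F(\mathbf x)=\min_{\ell\ge\ell_0}H(\ell,\mathbf x).$$
By (7.1), $H$ is strictly convex in $\ell$. It tends to infinity with $\ell$.

We check that $S[w_{\ell_0}]/G\ge2$. If $\ell_0=3+\max_ix_i$, the rightmost particle contributes at least $\sin(3k)/k\ge2$. If $\ell_0=n/2$, then (3.2) gives $w_{\ell_0}\ge e^{-n/2}g$, so the ratio is at least $\sqrt N$.

Thus $\partial_\ell H(\ell_0,\mathbf x)\le1-\frac23\cdot2<0$. The unique minimiser $\ell_*=\ell_*(\mathbf x)$ therefore exceeds $\ell_0$, and it is smooth in $\mathbf x$ by the implicit function theorem.

From now on $w$, $a$ and $k$ are evaluated at $\ell_*$, and $V=S[w]/G$. The equation $\partial_\ell H=0$ reads
$$\frac{S[aw]}G=V-1.\tag{7.3}$$
Since $0\le a\le\frac13$, it follows that $1\le V\le\frac32$.

*Step 3: the jump term.* A jump does not change $\ell_0$. So $\ell_*(\mathbf x)$ is admissible for $\mathbf x^j$, and
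$$F(\mathbf x^j)-F(\mathbf x)\le\frac{w(x_j)-Vg(x_j)/N}{G+g(x_j)/N}\le\frac32.$$
Summing the first inequality over $j$ gives
$$\mathcal JF\le V-\frac{VG}{G+1/N}\le\frac C{NG}.\tag{7.4}$$

*Step 4: the diffusion term.* At $\ell=\ell_*$,
$$\partial_iF=\partial_iH,\qquad\partial_i^2F=\partial_i^2H-\frac{(\partial_i\partial_\ell H)^2}{\partial_\ell^2H}\le\partial_i^2H.$$
Thus $|\partial_iF|\le C/G$, and we may bound $\mathcal AF$ from above by holding $\ell$ fixed:
$$\mathcal AF\le\frac{S[\mathcal Lw]}G+rV-\frac{S[w'g']}{NG^2}+\frac{V\,S[g'^2]}{N^2G^2}.$$
Since $w'g'\ge0$, (7.2) and (7.3) give
$$\mathcal AF\le r-\lambda(k)+(V-1)\big(r-\lambda(k)-\beta\big)+Cn^{-3}+\frac C{NG^2}.$$
Now $\lambda(k)+\beta\ge\lambda_0$ and $0\le V-1\le\frac12$. Therefore
$$\mathcal AF\le r-\frac12-\frac{\pi^2}{2\ell_*^2}+\frac12(r-\lambda_0)_++Cn^{-3}+\frac C{NG^2}.\tag{7.5}$$

Lemma 3 applies to $F$. Combining (7.4), (7.5), Lemma 4 and Corollary 6(b), we obtain
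$$\Lambda\ge\frac12+\frac{\pi^2}2\,\mathbb E\,\ell_*^{-2}-Cn^{-3}.\tag{7.6}$$

*Step 5: the size of $\ell_*$.* If $\max_ix_i\le3n$, then $\zeta(x_i)\le1$ for all $i$, so $1\le V\le e^{4-\ell_*}M/G$. Otherwise $\log M\ge3n$. In both cases
$$\ell_*\wedge2n\le\log M+\log(1/G)+4.$$
By Proposition 8 and Lemma 4(a), $\mathbb E[\ell_*\wedge2n]\le L_N+C$.

For every $\ell>0$,
$$\ell^{-2}\ge L_N^{-2}-2L_N^{-3}\big((\ell\wedge2n)-L_N\big).$$
For $\ell\le2n$ this is convexity, and for $\ell>2n$ the right side is negative. Hence $\mathbb E\ell_*^{-2}\ge L_N^{-2}-Cn^{-3}$, and (7.6) finishes the proof. ∎

Propositions 7 and 9 prove Theorem 1.

## 8. Proof of Theorem 2

Write $\varepsilon=n^{-3}\log n$.

**The rightmost particle.** Since $M\ge NG$, the variable $\log M-n-\log G$ is nonnegative. It dominates $\big((\max_iX^i\wedge3n)-n\big)_+$. By Proposition 8 and Lemma 4(a), its mean is at most $3\log n+C$. Markov's inequality and Corollary 6(d) prove (c). In particular, $\mathbb P(\max_iX^i>3n)\to0$.

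**The distance from $m$ to $\nu$.** Let $D=\int_0^{3n}|\Delta(z)|dz$. We claim that
$$\mathbb E[D\wedge1]\le C\varepsilon.\tag{8.1}$$
Define
$$\psi(x)=\int_0^x\big(1-e^{-2(4n-z)}\big)_+dz.$$
This function is regular, and $\mathcal L\psi=-\mathbf 1_{x<4n}$. Also $g/2\le\psi\le\min(x,4n)$, and $\psi'\ge\frac12$ on $[0,3n]$.

Apply Lemma 3 to $\log S[\psi]$. Using (2.3), Lemma 4 and $I[\psi]\le8n/(NG)$, we get
$$\mathbb E\frac1{m(\psi)}\ge\Lambda-\frac{Cn}N.$$
Put $\mu=\nu(\psi)\le C$. By (4.1), $1/\mu\le\lambda_0$. Theorem 1 therefore gives
$$\mathbb E\Big[\frac1\mu-\frac1{m(\psi)}\Big]\le\lambda_0-\Lambda+\frac{Cn}N\le C\varepsilon.\tag{8.2}$$

Let $D_\pm=\int_0^\infty\psi'(z)\Delta(z)_\pm\,dz$. Then $m(\psi)=\mu+D_+-D_-$ and $D_-\le\mu$. Corollary 6(a) gives $\mathbb ED_-\le Cn^{-9}$. Moreover
$$c\,(D_+\wedge1)\le\frac1\mu-\frac1{\mu+D_+}=\Big(\frac1\mu-\frac1{m(\psi)}\Big)+\frac{D_-}{m(\psi)(\mu+D_+)}.$$
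The last term is at most $CD_-/G$, whose mean is at most $Cn^{-9/2}$ by Cauchy–Schwarz. So (8.2) gives $\mathbb E[D_+\wedge1]\le C\varepsilon$. Since $D\le2(D_++D_-)$, this proves (8.1).

The measure $\nu$ is supported in $[0,n]$, so $D\ge2n\,m((3n,\infty))$. Replacing a test function $f$ by $f(\cdot\wedge3n)$ shows that
$$\|m-\nu\|_{BL}\le D+2m((3n,\infty))\le2D.$$
This norm is also at most $2$. Furthermore, $W_1(m,\nu)=D$ when $\max_iX^i\le3n$. Hence
$$\mathbb E\|m-\nu\|_{BL}\le C\varepsilon,\qquad W_1(m,\nu)=O_{\mathbb P}(\varepsilon).\tag{8.3}$$

**The expansion of $\nu$.** We have
$$\int_0^\infty e^{-x}\frac{\sin kx}k\,dx=\frac1{1+k^2},\qquad\Big|\frac{\sin kx}k-x+\frac{k^2x^3}6\Big|\le\frac{k^4x^5}{120}.$$
The contributions from $x>b$ are smaller than any power of $1/n$. So $c_N=1+k_0^2+O(n^{-4})$, and
$$\int(1+x)\,\big|\nu-\pi_{\min}-k_0^2\sigma\big|(dx)\le Cn^{-4}.\tag{8.4}$$
Since $k_0^2=\pi^2/n^2+O(\varepsilon)$, (8.3) and (8.4) prove the upper bound in (a).

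The distance $W_1$ is the $L^1$ distance between tail functions. The tail of $\sigma$ is
$$\sigma((z,\infty))=-\Big(\frac{z^2}2+\frac{z^3}6\Big)e^{-z},$$
which has $L^1$ norm $2$. By (8.4), $W_1(\nu,\pi_{\min})=2k_0^2+O(n^{-4})$. With (8.3), this proves (b).

**The lower bound in (a).** The function $g$ is admissible in the definition of $\|\cdot\|_{BL}$. Put
$$G_*=\pi_{\min}(g)+\frac{\pi^2}{n^2}\sigma(g)=\frac34-\frac{3\pi^2}{16n^2}.$$
The function $r(G)=\frac32(1/G-1)$ is convex and decreasing, and $r(G_*)=\frac12+\frac{\pi^2}{2n^2}+O(n^{-4})$. By Lemma 4(d) and Theorem 1,
$$|r'(G_*)|\,(\mathbb EG-G_*)\ge r(G_*)-\mathbb Er=3\pi^2\varepsilon+O(n^{-3}).$$
Thus $\mathbb EG-G_*\ge c\varepsilon$, which proves the lower bound. ∎
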